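\documentclass[journal,draftcls,onecolumn]{IEEEtran}
\usepackage{cite,amsmath,amssymb}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{construction}{Construction}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Turbo Codes with a Fixed Constituent Encoder Achieve Capacity under Turbo Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that turbo codes achieve capacity under the ordinary turbo decoding algorithm, with a constituent encoder that stays fixed as the gap to capacity closes. The systematic bits are punctured and the interleaver is spatially coupled. On the binary erasure channel (BEC), two copies of \emph{any} recursive encoder whose two polynomials have equal degree achieve capacity at every rate of at least $1/2$. This includes the $4$-state encoder, the $8$-state 3GPP encoder, and the original $16$-state encoder. On general binary memoryless symmetric channels the same holds for almost every encoder of sufficiently large constant memory, and one code serves all channels simultaneously. With $q$ constituent encoders the range of rates is $[1/q,1)$, and every encoder works on all symmetric channels once $q$ is large enough. Finally, we show that this range cannot be extended, and that systematic turbo codes of memory $\nu$ never achieve capacity: their best gap is $2^{-\Theta(\nu)}$.
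\end{abstract}

\section{Introduction}

Turbo codes \cite{ber93} come remarkably close to capacity with two small convolutional encoders and an iterative decoder. Their decoding thresholds can be computed by density evolution \cite{mct}. On the binary erasure channel (BEC), Rosnes and Ytrehus \cite{ros06} characterized the failures of the decoder exactly in terms of \emph{turbo stopping sets}. These tools evaluate a given code, but they leave open whether the remaining gap to capacity can be closed.

For low-density parity-check codes the answer is known. Spatial coupling gives capacity on all binary memoryless symmetric (BMS) channels as the degrees grow \cite{kru13}. Puncturing allows bounded complexity on the BEC \cite{psu05,oba13}. Kasai \cite{kas26} recently proved that coupled MacKay--Neal codes, which have punctured variables and fixed degrees, achieve capacity on BMS channels at the rates $3/4,3/5,3/6,\dots$.

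Less is known for turbo codes. Moloudi \emph{et al.} \cite{mol17} introduced spatially coupled turbo codes and proved threshold saturation on the BEC, but the thresholds of their parallel concatenations stay away from capacity. Qiu \emph{et al.} \cite{qiu22} approached the capacity of the BEC with $2$-state encoders by repeating some information bits, with a repetition factor that must tend to infinity. The survey \cite{qiu26} lists this as the first capacity result for coupled turbo-like codes. We know of no capacity result for a fixed turbo structure, even on the BEC, and of none for turbo decoding on general BMS channels.

In this work we fix the constituent encoder, of memory $\nu$, and the number $q\ge2$ of its copies. The classical case is $q=2$, and larger $q$ gives multiple turbo codes \cite{div95}. We vary only the interleavers and the puncturing, and we set a vanishing fraction of the inputs to zero. Performance is measured by the bit error probability. We prove that capacity is achieved at all rates in $[1/q,1)$
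\begin{enumerate}
\item on the BEC, for every encoder and every $q$ (Theorem~\ref{th:bec});
\item on all BMS channels, for every encoder and all sufficiently large $q$ (Theorem~\ref{th:many});
\item on all BMS channels, for every $q$ and all but a fraction $8/\nu$ of the encoders of memory $\nu\ge\nu_0(q)$ (Theorem~\ref{th:two}).
\end{enumerate}
The number of iterations is polynomial in the inverse of the gap and of the target error probability, and it does not depend on the length. The codes are nonsystematic. Theorems~\ref{th:sys} and \ref{th:conv} show that this is necessary, and they determine the order of the exponent of the gap for systematic codes.

Nonsystematic turbo codes have been studied before, and their decoders are known to need help to get started \cite{cos02}. Coupling supplies this help. That puncturing can make bounded complexity possible is the lesson of \cite{psu05,oba13,kas26}, and we use the potential method of \cite{yed12,kum14}. The main new step is an inequality that bounds the conditional entropy of a fixed convolutional code by the entropy of a combination of its input messages, with no loss at capacity.

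Section~\ref{sec:pre} fixes the notation. Section~\ref{sec:de} reduces capacity achievement to the inequality just mentioned. The inequality is proved for the BEC in Section~\ref{sec:bec} and for BMS channels in Section~\ref{sec:bms}. Section~\ref{sec:sys} treats systematic codes and low rates, and Section~\ref{sec:end} concludes the paper.

\section{Preliminaries}\label{sec:pre}

In this section we describe the channels, the codes, and the decoder. Logarithms are to base $2$.

\subsection{BMS Channels}

For an output of a BMS channel $a$, let $\lambda$ be the likelihood of input $1$ divided by that of input $0$, and let $\tau=(1-\lambda)/(1+\lambda)$. Given input $0$ we have $\lambda<\infty$ and $\E\lambda\le1$, and we define
\[
H(a)=\E\log(1+\lambda),\quad C(a)=1-H(a),\quad B(a)=\E\sqrt\lambda,\quad \chi_k(a)=\E\tau^{2k},\quad \chi=\chi_1 .
\]
Thus $C(a)$ is the capacity. We identify $a$ with the law of $|\tau|$ on $[0,1]$. The set of channels is then compact under weak convergence. Convex combinations are mixtures known to the receiver, and $\|\cdot\|$ is the total variation norm of a signed measure.

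The product $ab$ observes one bit independently through $a$ and $b$. The useless channel is $\one$ and the perfect channel is $\zero$. We write $a\preceq b$ if $b$ is a degraded version of $a$. Products and mixtures preserve this order, and $\chi_k$ decreases under degradation. The following facts are standard \cite{mct,kum14}. With $\omega_k=1/(2k(2k-1)\ln2)$, which sum to $1$,
\begin{gather}
\ip ab:=H(ab)=\sum_{k\ge1}\omega_k(1-\chi_k(a))(1-\chi_k(b)),\label{eq:ip}\\
B^2\le1-\chi\le H\le B,\qquad \chi\le2C,\qquad B(ab)=B(a)B(b).\label{eq:std}
\end{gather}
By (\ref{eq:ip}), $\ip\cdot\cdot$ extends to a positive semidefinite bilinear form. In particular, $H(a^2)\ge\ip a\one^2=H(a)^2$. Also, if $a\preceq a'$ and $b\preceq b'$, then
\begin{equation}\label{eq:ord}
0\le\ip{a'-a}{b}\le\ip{a'-a}{b'}\le H(a')-H(a).
\end{equation}

\begin{lemma}\label{lem:sq}
For all channels $a$ and $b$, $H(a^2b)\le B(b)H(a^2)$.
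\end{lemma}
\begin{IEEEproof}
Let $r_k=H(a^2b^k)$. We may assume $r_0>0$. The Cauchy--Schwarz inequality gives $r_k=\ip a{ab^k}\le\sqrt{r_0r_{2k}}$. Hence $r_1/r_0\le(r_{2^j}/r_0)^{2^{-j}}\le B(b)r_0^{-2^{-j}}$. Let $j\to\infty$.
\end{IEEEproof}

\subsection{Encoders and Turbo Codes}

An \emph{encoder} of memory $\nu\ge1$ is a ratio $G=g_1(D)/g_0(D)$ of coprime binary polynomials, both of degree $\nu$ and with constant term $1$. It maps the input $u=fg_0$ to the parity sequence $p=fg_1$, and its state at time $t$ is $(f_{t-1},\dots,f_{t-\nu})$. The paths that are in the zero state at times $0$ and $n$ form the code
\[
\mathcal C_n=\{(u,p):\deg u,\deg p<n,\ g_1u=g_0p\}=\{(fg_0,fg_1):\deg f<n-\nu\}.
\]

A \emph{turbo code with $q$ branches} takes $K$ information bits and pads them with \emph{frozen} zeros. The resulting block is permuted by $q$ interleavers and fed to $q$ copies of $G$, which start in the zero state. A subset of the parity bits is transmitted. A \emph{systematic} code also transmits all information bits, and a \emph{nonsystematic} code transmits none. With $N$ transmitted bits, the rate is $K/N$.

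\subsection{Turbo Decoding}

Each trellis section produces an extrinsic likelihood ratio, initially $1$. In each iteration, the a priori ratio of a section is the channel ratio of its information bit times the extrinsic ratios of this bit in the other branches. It is $0$ for a frozen bit. Every branch then runs the forward-backward algorithm on its whole trellis. The final decision uses the channel ratio times all $q$ extrinsic ratios, and ties count as errors. By symmetry we assume that the all-zero word is sent. Let $P_b$ be the error probability averaged over the information bits.

\begin{definition}\label{def:cap}
Let $\mathcal W$ be the class of BECs or the class of all BMS channels. The pair $(G,q)$ \emph{achieves capacity on $\mathcal W$} if the following holds for all $R\in[1/q,1)$ and $\epsilon\in(0,1-R]$. There are an integer $\ell$ and arbitrarily long nonsystematic turbo codes of rate at least $R$, built from $q$ copies of $G$, each of which has $P_b\le\epsilon$ after $\ell$ iterations on every $W\in\mathcal W$ with $C(W)\ge R+\epsilon$.
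\end{definition}

\section{A Condition for Achieving Capacity}\label{sec:de}

In this section we construct the interleavers and reduce their analysis to a property of a single trellis.

\begin{construction}\label{con}
Fix an integer $s\ge2$ and $\rho\in(0,1]$. Let $w=s^2$ and $L=s^3$, and let $M$ be a multiple of $w$. The information bits form $L$ groups of $M$ bits. Each trellis consists of $L+w-1$ consecutive segments of $M$ sections. Independently for each branch, split each group $i$ at random into $w$ equal parts and assign one part to each of the segments $i,\dots,i+w-1$. Fill the free places with frozen bits, and order each segment at random. Keep each parity bit independently with probability $\rho$.
\end{construction}

On a channel $W$, a parity bit is seen through $V=\rho W+(1-\rho)\one$. An information bit is seen through $S$, where $S=\one$ for a nonsystematic code and $S=W$ for a systematic code.

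\subsection{Density Evolution}

Consider a uniformly random path in the two-sided infinite trellis. Observe its inputs through a channel $x$ and its parity bits through $V$. Let $F(x)$ be the channel from $u_0$ to all observations except that of $u_0$. By martingale convergence, its likelihood ratio is the limit of the ratios computed on the windows $[-r,r]$ with uniform boundary metrics. The map $F$ preserves $\preceq$. Starting from $y_i^{(0)}=\one$, define
\begin{equation}\label{eq:de}
a_i^{(\ell)}=\begin{cases}S(y_i^{(\ell)})^{q-1},&1\le i\le L,\\ \zero,&\text{otherwise,}\end{cases}\qquad
x_j^{(\ell)}=\frac1w\sum_{k=0}^{w-1}a_{j-k}^{(\ell)},\qquad
y_i^{(\ell+1)}=\frac1w\sum_{k=0}^{w-1}F(x_{i+k}^{(\ell)}).
\end{equation}
Density evolution is usually justified for windowed decoders \cite{mct}. The next lemma covers the full decoder, uniformly in the channel.

\begin{lemma}\label{lem:de}
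Fix $s$ and $\rho$. There is a sequence of outcomes of Construction~\ref{con}, with $M\to\infty$ and with the fraction of kept parity bits tending to $\rho$, that has the following property. For every $\ell$ and every compact set $\mathcal K$ of channels $W$ for which $S\ne\zero$ and $V\neq\zero$, after $\ell$ iterations
\[
\limsup_{M\to\infty}\ \sup_{W\in\mathcal K}P_b\ \le\ \sup_{W\in\mathcal K}\ \max_{1\le i\le L}H\bigl(S(y_i^{(\ell)})^q\bigr).
\]
\end{lemma}
\begin{IEEEproof}
Form a graph by joining consecutive sections and joining each information bit to its $q$ sections. Mark it with segments, groups, and punctured positions. As $M\to\infty$, the neighborhood of a random section converges in law to that of a random tree. In this tree each trellis is infinite and lies in one segment $j$. Its sections have independent puncturing marks and independent groups, uniform on $\{j-w+1,\dots,j\}$, where a group outside $[1,L]$ means a frozen bit. Each information bit of group $i$ leads to $q-1$ new trellises, in independent segments uniform on $\{i,\dots,i+w-1\}$.

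The neighborhoods of two independent random sections are asymptotically independent, so the empirical law of the neighborhoods converges in probability. We fix a sequence of outcomes along which it converges for every radius. By compactness, it suffices to consider channels $W_M\to W\in\mathcal K$.

On the tree with channel $W$, define the messages as limits over growing windows. The a priori ratios along a trellis come from disjoint subtrees and are independent, so the laws of the messages obey (\ref{eq:de}). If $x,V\ne\zero$, then $F(x)\ne\zero$. Indeed, with positive probability all ratios on the support of $(g_0,g_1)$ are positive, and then adding this word flips $u_0$ and changes every path weight by a bounded factor. Hence $x_j^{(\ell)}\ne\zero$ for every segment $j$ and every $\ell$.

We next show that distant sections have little influence. Call $\nu$ consecutive sections \emph{mixing} if all their a priori and parity ratios lie in $(1/A,A)$. On the tree this has positive probability for a large constant $A$. Any two states are joined by exactly one path of length $\nu$, so a mixing block has a positive transfer matrix with bounded entry ratios. By Birkhoff's theorem \cite{bir57}, such a matrix brings any two nonzero nonnegative vectors within a bounded distance in Hilbert's projective metric, and contracts that metric by a fixed factor less than $1$. Nonnegative matrices do not expand the metric. The vectors never vanish, since the zero path has weight $1$. Thus, if a window contains many disjoint mixing blocks on each side of a section, the extrinsic ratio is within a factor close to $1$ of the ratio computed from this window, \emph{whatever the values outside it}.

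Let $\mu^{(\ell)}$ be the extrinsic ratio at a random section. Let $\mu_r^{(\ell)}$ be the same ratio when all iterations use windows of radius $r$. We claim that $\mu_r^{(\ell)}-\mu^{(\ell)}\to0$ in probability, on the tree as $r\to\infty$, and in the code as $M\to\infty$ and then $r\to\infty$. The ratio $\mu_r^{(\ell)}$ is a continuous function of finitely many channel ratios, since all denominators are at least $1$. So the claim for $\ell$ implies that the messages of iteration $\ell$ and the channel ratios in any fixed neighborhood converge jointly in law to those of the tree.

The claim is trivial for $\ell=0$. Assume it for $\ell$. Choose $r_0$ so that, on the tree, the window of radius $r_0$ has many mixing blocks on each side with probability close to $1$. For large $r$ and $M$, the inputs of the two decoders in this window are close to each other, and close in law to those of the tree. With probability close to $1$, each decoder's output is therefore close to the same continuous function of its inputs in this window. This proves the claim for $\ell+1$.

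Finally, the decision ratio $\lambda$ of a bit in group $i$ converges in law to that of $S(y_i^{(\ell)})^q$. The event $\{\lambda\ge1\}$ is closed, and $\Pr(\lambda\ge1)\le\E\log(1+\lambda)$.
\end{IEEEproof}

\subsection{The Potential}

Take a uniformly random path of $n$ sections with a uniform initial state, observed through $x$ and $V$ as above. Let $n\Phi_n(x)$ be its entropy given the observations. Let $n\Phi_n^0(x)$ be its entropy given also both end states. By symmetry, this is the conditional entropy of a random word of $\mathcal C_n$. Conditioning on an intermediate state shows that $n\Phi_n^0$ is superadditive. Also, $\Phi_n^0\le\Phi_n\le\Phi_n^0+2\nu/n$. Hence both sequences have a common limit $\Phi(x)=\Phi(x,V)$, and
\begin{equation}\label{eq:fek}
\Phi_n(x)\le\Phi(x)+2\nu/n .
\end{equation}

\begin{lemma}\label{lem:der}
If $x\preceq x'$ and $n\ge\nu$, then $0\le\Phi_n(x')-\Phi_n(x)\le H(x')-H(x)$ and
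\[
\Phi_n(x')-\Phi_n(x)\ge\ip{x'-x}{F(x')}-n^2\|x'-x\|^2 .
\]
\end{lemma}
\begin{IEEEproof}
Allow a separate channel for each input. The conditional entropy is multilinear in these $n$ channels and takes values in $[0,n+\nu]$. By the chain rule, it depends on the channel $x_t$ of $u_t$ only through the term $\ip{x_t}{e_t}$, where $e_t$ is the extrinsic channel of $u_t$. Along the segment from $x$ to $x'$, the derivative of $\Phi_n$ is therefore the average of $\ip{x'-x}{e_t}$ over $t$. The second derivative is at most $2n^2\|x'-x\|^2$ in absolute value. At $x'$ we have $F(x')\preceq e_t$. Now apply (\ref{eq:ord}).
\end{IEEEproof}

\begin{definition}
The \emph{potential} of a channel $y$ is $U(y)=(q-1)H(Sy^q)-q\,\Phi(Sy^{q-1},V)$.
\end{definition}

The next lemma is a finite-time form of threshold saturation \cite{yed12,kum14}.

\begin{lemma}\label{lem:sat}
There is a constant $A=A(q,\nu)$ such that for all $s$, $S$, and $V$, some channel $y$ satisfies
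\[
U(y)\le As^{-1/3}\qquad\text{and}\qquad H\bigl(S(y_i^{(s^4)})^q\bigr)\le H(Sy^q)\quad(1\le i\le L).
\]
If $S$ and $V$ are BECs, then so is $y$.
\end{lemma}
\begin{IEEEproof}
In (\ref{eq:de}), replace the condition $1\le i\le L$ by $i\ge1$. This only degrades the channels, so we work with the new recursion. By induction, its channels become worse as the position grows and better as $\ell$ grows. They are BECs if $S$ and $V$ are.

Since entropies lie in $[0,1]$, there is an $\ell<s^4$ for which $y_i=y_i^{(\ell)}$ and $y_i^+=y_i^{(\ell+1)}$ satisfy
\begin{equation}\label{eq:time}
\sum_{i=1}^{2L}\bigl(H(y_i)-H(y_i^+)\bigr)\le2L/s^4=2/s .
\end{equation}
We omit the superscript $\ell$ from $a_i$ and $x_j$ as well. Likewise, one of the $s$ positions $m\in\{L,L+w,\dots,2L-w\}$ satisfies $H(a_{m+w})-H(a_m)\le1/s$. We take $y=y_m$. The second assertion then follows from monotonicity.

Let $n=\max(\nu,\lceil s^{1/3}\rceil)$. Apply Lemma~\ref{lem:der} to $x_{j-1}\preceq x_j$ for $1\le j\le m+w-1$, using $\|x_j-x_{j-1}\|\le2/w$. Expand $x_j-x_{j-1}$ as an average of differences $a_i-a_{i-1}$. The terms with $i>m$ are nonnegative by (\ref{eq:ord}), and we drop them. This gives
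\[
\Phi_n(x_{m+w-1})\ge\sum_{i=1}^m\ip{a_i-a_{i-1}}{y_i^+}-\frac{8n^2}s
\ge\sum_{i=1}^m\ip{a_i-a_{i-1}}{y_i}-\frac{8n^2+2}s ,
\]
where the last step uses (\ref{eq:ord}) and (\ref{eq:time}).

The term with $i=1$ equals $H(Sy_1^q)$. For $i\ge2$ we have $\|y_i-y_{i-1}\|\le2/w$. Expanding the powers to first order in $y_i-y_{i-1}$ gives
\[
\ip{a_i-a_{i-1}}{y_i}=\frac{q-1}q\bigl(H(Sy_i^q)-H(Sy_{i-1}^q)\bigr)+O_q(w^{-2}).
\]
The sum is therefore at least $\frac{q-1}qH(Sy_m^q)-O_q(1/s)$. On the other hand, $x_{m+w-1}\preceq a_{m+w}$. By Lemma~\ref{lem:der} and (\ref{eq:fek}), $\Phi_n(x_{m+w-1})\le\Phi(a_m)+2\nu/n+1/s$. Comparing the two bounds gives $U(y_m)\le As^{-1/3}$.
\end{IEEEproof}

\begin{theorem}\label{th:crit}
Suppose that, with $S=\one$, all $V,y\in\mathcal W$ with $C(V)>1/q$ satisfy
\begin{equation}\label{eq:crit}
U(y)\ge\min\{\tfrac12,\ qC(V)-1\}\,H(y^q).
\end{equation}
Then $(G,q)$ achieves capacity on $\mathcal W$, with $\ell=O_{q,\nu}(\epsilon^{-24})$ iterations.
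\end{theorem}
\begin{IEEEproof}
Take $\rho=1/(q(R+\epsilon/2))<1$, so that $V\ne\zero$. As $M\to\infty$, the rate tends to $(R+\epsilon/2)L/(L+w-1)$, which exceeds $R$ if $s\ge2/\epsilon$. If $C(W)\ge R+\epsilon$, then $qC(V)-1\ge\epsilon/2$. By (\ref{eq:crit}), the channel in Lemma~\ref{lem:sat} has $H(y^q)\le2As^{-1/3}/\epsilon$. This is at most $\epsilon/2$ for some $s=O(\epsilon^{-6})$. Apply Lemma~\ref{lem:de} with $\ell=s^4$.
\end{IEEEproof}

\section{The Binary Erasure Channel}\label{sec:bec}

On the BEC, $\Phi$ is the dimension per section of the subcode supported on the erasures. We bound it by looking at the erased columns of the parity-check matrix from both ends.

\begin{lemma}\label{lem:bec}
Let $x$ and $V$ be BECs with erasure probabilities $e_1$ and $e_2$. Put $\alpha=e_1e_2$ and $\beta=(1-e_1)(1-e_2)$. If $\alpha=0$, then $\Phi=0$. Otherwise, for every encoder,
\[
\Phi(x,V)\le\frac{\alpha^2}{\alpha+\beta}.
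\]
\end{lemma}
\begin{IEEEproof}
In the parity check $g_1u+g_0p=0$, the columns of $u_t$ and $p_t$ are $D^tg_1$ and $D^tg_0$. Let $E_t$ be the span of the erased columns at times $0,\dots,t-1$. Let $J_t$ be the event $D^t(g_0+g_1)\in E_t$, and let $P$ be the average of $\Pr(J_t)$ over $0\le t<n$. Note that $J_t$ depends only on the erasures before time $t$.

Both columns at time $t$ have degree $t+\nu$, and all elements of $E_t$ have smaller degree. So the nullity of the erased columns grows at time $t$ exactly when both bits are erased and $J_t$ occurs, and then it grows by one. Hence $\Phi_n^0=\alpha P$.

The rank $\dim E_n$ is at least the number of distinct lowest-order terms of elements of $E_n$. The term $D^t$ occurs if at least one bit at time $t$ is erased. Let $D^d$ be the lowest-order term of $g_0+g_1\neq0$. Then $D^t$ also occurs if $J_{t-d}$ holds, and this event is independent of the erasures at time $t$. Thus the expected rank is at least $n(1-\beta)+\beta(nP-d)$.

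The expected number of erased columns is $n(e_1+e_2)=n(1+\alpha-\beta)$. Subtracting the rank gives $\alpha P\le\alpha-\beta P+d/n$. For $\alpha>0$ this yields $\limsup P\le\alpha/(\alpha+\beta)$.
\end{IEEEproof}

\begin{theorem}\label{th:bec}
For every encoder $G$ and every $q\ge2$, the pair $(G,q)$ achieves capacity on the BEC.
\end{theorem}
\begin{IEEEproof}
Let $y$ and $V$ have erasure probabilities $z$ and $e<1-1/q$. Apply Lemma~\ref{lem:bec} with $e_1=z^{q-1}$ and $e_2=e$. Since $(q-1)(1-e)\ge e$,
\[
\beta z=(1-e)(1-z)(z+z^2+\dots+z^{q-1})\ge e(1-z)z^{q-1}=\alpha(1-z).
\]
Hence $\Phi\le\alpha z=ez^q$. It follows that $U(y)\ge(q-1-qe)z^q=(qC(V)-1)H(y^q)$, and Theorem~\ref{th:crit} applies.
\end{IEEEproof}

\begin{example}
Two copies of any one of the encoders
\[
\frac{1+D^2}{1+D+D^2},\qquad\frac{1+D+D^3}{1+D^2+D^3},\qquad\frac{1+D^4}{1+D+D^2+D^3+D^4}
\]
achieve the capacity of the BEC at all rates in $[1/2,1)$. The first two appear in \cite{ros06}, the second is the 3GPP encoder, and the third is the encoder of \cite{ber93}.
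\end{example}

\section{General BMS Channels}\label{sec:bms}

We now prove (\ref{eq:crit}) for general channels. When $x$ is reliable we bound $\Phi$ through the code. When $x$ is unreliable we bound
\[
\Psi(x,V)=\Phi(x,V)-H(x)+C(V)
\]
through the dual code. Throughout, $\lambda^c$ and $\tau^c$ denote products over the support of a word $c$.

\subsection{Bounds for Every Encoder}

An \emph{event} is a nonzero codeword that is not a sum of two nonzero codewords with disjoint supports. Every codeword is a sum of events with disjoint supports. The input weight $i$ and parity weight $j$ of an event are at least $2$, since no multiple of $g_0$ or $g_1$ is a monomial. Define
\[
T(a,b)=\sum a^{i-2}b^{j-2}\qquad(a,b\ge0),
\]
where the sum is over the events that start at time $0$.

\begin{lemma}\label{lem:T}
Let $1/2\le b<1$, $\Lambda=\nu/(1-b)$, and $a\Lambda\le1/2$. Then $T(a,b)\le8\Lambda$, and the events with $i\ge3$ contribute at most $8a\Lambda^2$. The same holds for $T(b,a)$, with $j$ in place of $i$.
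\end{lemma}
\begin{IEEEproof}
Inside an event, $u$ and $p$ cannot both vanish at $\nu$ consecutive times, since the parts before and after would separately satisfy $g_1u=g_0p$. So between two consecutive input ones at distance $d$ there are at least $\lfloor(d-1)/\nu\rfloor$ parity ones. An event is determined by its $i-1$ distances, and $\sum_{d\ge1}b^{\lfloor(d-1)/\nu\rfloor}=\Lambda$. The events of input weight $i$ thus contribute at most $4a^{i-2}\Lambda^{i-1}$. Sum over $i$. For $T(b,a)$, exchange $g_0$ and $g_1$.
\end{IEEEproof}

\begin{lemma}\label{lem:union}
For all $x$ and $V$,
\[
\Phi(x,V)\le H(x^2)\,T(B(x),B(V)),\qquad \Psi(x,V)\le2\chi(x)^2\chi(V)^2\,T(\chi(V),\chi(x)).
\]
\end{lemma}
\begin{IEEEproof}
We have $n\Phi_n^0=\E\log\sum_{c\in\mathcal C_n}\lambda^c$. The sum is at most the product of $1+\lambda^c$ over the events $c\in\mathcal C_n$. For an event with weights $(i,j)$, Lemma~\ref{lem:sq} gives
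\[
\E\log(1+\lambda^c)=H(x^iV^j)\le H(x^2)B(x)^{i-2}B(V)^j .
\]
Each event has at most $n$ shifts in $\mathcal C_n$, and the first bound follows.

For the second bound, let $X=(u,p)$ be uniform on \emph{all} $2^{2n}$ words. Let $O$ be its observation through $x$ and $V$, and let $\sigma=g_1u+g_0p$. The map $X\mapsto\sigma$ has kernel $\mathcal C_n$ and rank $n+\nu$. Hence
\[
I(\sigma;O)=n+\nu-H(X|O)+H(X|\sigma,O)=\nu+n\bigl(\Phi_n^0-H(x)+C(V)\bigr).
\]
Dropping $2\nu$ bits of $\sigma$ does not affect the limit. So, with $\sigma'=(\sigma_\nu,\dots,\sigma_{n-1})$,
\begin{equation}\label{eq:psi}
\Psi=\lim_{n\to\infty}I(\sigma';O)/n .
\end{equation}
In reversed time, the checks that define $\sigma'$ span the code $\mathcal C_n'$ obtained from $\mathcal C_n$ by exchanging $u$ and $p$. By symmetry, $I(\sigma';O)$ is the divergence of the law of $O$ given $\sigma'=0$ from the law of $O$. The ratio of these laws is $\sum_{c\in\mathcal C_n'}\tau^c$. Under the law of $O$, the $\tau$'s are independent with mean zero and variances $\chi(x)$ and $\chi(V)$. Jensen's inequality gives
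\[
I(\sigma';O)\le\log\E\Bigl(\sum_{c\in\mathcal C'_n}\tau^c\Bigr)^2=\log\sum_{(u,p)\in\mathcal C_n}\chi(V)^{\mathrm{wt}(u)}\chi(x)^{\mathrm{wt}(p)} .
\]
Decompose into events again and use $\log(1+z)\le2z$.
\end{IEEEproof}

For the rest of this section let $x=Sy^{q-1}$, $h_k=H(Sy^k)$, and $h=h_q$. By the definition of $\Psi$,
\begin{equation}\label{eq:U}
U(y)=qC(V)-H(S)+\Delta-q\Psi(x,V),\qquad\text{where }\Delta=h_0-qh_{q-1}+(q-1)h_q .
\end{equation}
We also note that $\Phi(x,V)\le h/4$ implies $U(y)\ge h/2$.

\begin{lemma}\label{lem:delta}
We have $\Delta\ge0$. If $S=\one$, then $\Delta\ge\chi(x)^2/16$.
\end{lemma}
\begin{IEEEproof}
The number $d_k=h_{k-1}-2h_k+h_{k+1}$ is the mutual information between two observations through $y$, given one through $Sy^{k-1}$. So $d_k\ge0$. With $r=\lfloor q/2\rfloor$,
\[
\Delta=\sum_{k=1}^{q-1}kd_k\ge\sum_{k=1}^{2r-1}\min(k,2r-k)d_k=h_0-2h_r+h_{2r}\ge0 .
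\]
If $S=\one$, then $h_0=1$ and $h_{2r}\ge h_r^2$, so $\Delta\ge C(y^r)^2$. Finally, $\chi(x)\le2C(x)\le2C(y^{2r})\le4C(y^r)$.
\end{IEEEproof}

\begin{theorem}\label{th:many}
For every $\nu$ there is a $q_0$ such that, for every encoder $G$ of memory $\nu$ and every $q\ge q_0$, the pair $(G,q)$ achieves capacity on all BMS channels.
\end{theorem}
\begin{IEEEproof}
We verify (\ref{eq:crit}) for $q$ large in terms of $\nu$. Degrading $V$ increases $\Phi$, so we may assume $1/q<C(V)\le2/q$.

Suppose first that $H(x)\ge q^{-1/4}$. By (\ref{eq:std}), $\chi(x)\le1-q^{-1/2}$ and $\chi(V)\le4/q$. Lemmas~\ref{lem:T}--\ref{lem:delta} give $q\Psi\le256\nu q^{-1/2}\chi(x)^2\le\Delta$. By (\ref{eq:U}), $U(y)\ge qC(V)-1$, which implies (\ref{eq:crit}).

Now let $H(x)<q^{-1/4}$. Apply Lemma~\ref{lem:sq} with $a=y^{\lceil q/2\rceil}$. For $q\geq5$ it gives
\[
H(x^2)\le B(y)^{q-3}h\le B(x)^{1/2}h\le H(x)^{1/4}h .
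\]
For $1\le r\le q$ we have $B(V^r)\le(1-1/q)^{r/2}\le1-r/(4q)$. Lemmas~\ref{lem:T} and \ref{lem:union}, with $\Lambda=4\nu q/r$, therefore show that
\begin{equation}\label{eq:rep}
\Phi(x,V^r)\le h/4\qquad\text{whenever}\qquad H(x)^{1/4}\le r/(128\nu q).
\end{equation}
If $H(x)\le q^{-5}$, we may take $r=1$, and $U(y)\ge h/2$.

In the remaining range $q^{-5}<H(x)<q^{-1/4}$, take $r=\lceil128\nu q^{15/16}\rceil\le q$. The difference $H(x)-\Phi(x,V)$ is the rate of mutual information between the path and the parity observations, given the input observations. It is subadditive over $r$ conditionally independent observations. Since $h\le H(x)$, (\ref{eq:rep}) gives
\[
H(x)-\Phi(x,V)\ge\frac{H(x)-\Phi(x,V^r)}r\ge\frac{3H(x)}{4r}.
\]
Next, $h_{2k}=\ip{y^{k-1}}{y^{k+1}}\le\sqrt{h_{2k-2}h_{2k+2}}$, so the ratios $h_{2k+2}/h_{2k}$ are nondecreasing. With $k=\lfloor(q-1)/2\rfloor$,
\[
h/H(x)\ge h_{2k+2}/h_{2k}\ge h_{2k}^{1/k}\ge q^{-5/k}=1-O(q^{-1}\log q).
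\]
Therefore
\[
U(y)=(q-1)h-qH(x)+q\bigl(H(x)-\Phi\bigr)\ge H(x)\Bigl(\frac{3q}{4r}-O(\log q)\Bigr)\ge h .
\]
Theorem~\ref{th:crit} now applies.
\end{IEEEproof}

\subsection{A Fixed Number of Branches}

To treat two branches, we impose a condition on the first $\nu$ sections of the trellis. It is a spectrum condition of the kind used by Shulman and Feder \cite{shu99}.

\begin{definition}
Let $\mathcal A=\{(fg_0,fg_1)\bmod D^\nu:f_0=1\}$. The encoder is \emph{good} if, for all $i$ and $j$, at most $\nu^32^{-\nu}\binom\nu i\binom\nu j$ words of $\mathcal A$ have input weight $i$ and parity weight $j$.
\end{definition}

\begin{lemma}\label{lem:good}
For large $\nu$, all but a fraction $8/\nu$ of the encoders of memory $\nu$ are good. For fixed $b<1$, both $T(\nu^{-3},b)$ and $T(b,\nu^{-3})$ tend to $0$ as $\nu\to\infty$, uniformly over good encoders.
\end{lemma}
\begin{IEEEproof}
Choose the inner coefficients of $g_0$ and $g_1$ uniformly. For each of the $2^{\nu-1}$ residues $f$ with $f_0=1$, the word $(fg_0,fg_1)\bmod D^\nu$ is uniform on the $4^{\nu-1}$ pairs with constant terms $1$. By Markov's inequality, each of the $\nu^2$ conditions with $i,j\ge1$ fails with probability at most $2/\nu^3$. There are at most $2^d/d$ irreducible polynomials of degree $d$. Each divides $g_0$ with probability at most $2^{-d}$ if $d<\nu$, and at most $2^{1-\nu}$ if $d=\nu$. So $g_0$ and $g_1$ have a common factor with probability at most $\ln2+o(1)<3/4$. This proves the first assertion.

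For the second, we may assume $b\ge1/2$. By Lemma~\ref{lem:T}, the events with $i\ge3$ contribute $O(1/\nu)$ to $T(\nu^{-3},b)$. An event with input $1+D^d$ truncates to a word of $\mathcal A$ with input weight at most $2$. Its parity weight $j'$ must then satisfy $\binom\nu{j'}\ge2^\nu/\nu^5$, so $j'\ge\nu/3$ for large $\nu$. The parity weight of the event is thus at least the mean of $\nu/3$ and $\lfloor(d-1)/\nu\rfloor$. These events contribute at most $4b^{\nu/6}\nu/(1-\sqrt b)\to0$. The other limit is symmetric.
\end{IEEEproof}

\begin{lemma}\label{lem:exp}
For every $\delta>0$ there is a $\gamma>0$ such that the following holds for all good encoders of large enough memory, and all $x$ and $V$. If $H(x)\le C(V)-\delta$, then $\Phi\le2^{-\gamma\nu}$. If $H(x)\ge C(V)+\delta$, then $\Psi\le2^{-\gamma\nu}$.
\end{lemma}
\begin{IEEEproof}
Let $Z$ be the sum of $\xi=\log(1+\lambda)$ over the $2\nu$ positions of $\nu$ sections, so that $\E Z=\nu(1+H(x)-C(V))$. Each $\xi$ is nonnegative and has $\E2^\xi\le2$. By Taylor expansion, there is an absolute constant $A$ with
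\begin{equation}\label{eq:mgf}
\E2^{\theta(Z-\E Z)}\le2^{A\theta^2\nu}\qquad(|\theta|\le1/2).
\end{equation}

\emph{The bound on $\Phi$.} By the chain rule, $\Phi$ is at most the entropy of $u_0$ given the state at time $0$ and the observations of the next $\nu$ sections. This is at most $\E\log(1+\sum_{c\in\mathcal A}\lambda^c)$. The law of the $\lambda$'s is invariant under permutations of the input positions and of the parity positions. By concavity, we may average the sum over these permutations. Since the encoder is good, the average is at most $\nu^32^{-\nu}\prod(1+\lambda)$. Using $\log(1+z)\le2z^\theta/\theta$ for $0<\theta\le1/2$, we obtain
\[
\Phi\le\E\log(1+\nu^32^{Z-\nu})\le(2\nu^3/\theta)\,2^{(A\theta^2-\theta\delta)\nu}.
\]
Choose $\theta$ small.

\emph{The bound on $\Psi$.} By (\ref{eq:psi}), it suffices to bound $I(\sigma_t;O\,|\,\sigma_\nu,\dots,\sigma_{t-1})$. The bit $\sigma_t$ is uniform, and it is independent of all earlier syndrome bits together with the part of $X$ up to time $t-\nu$. Conditioning on all of these can only increase the information, and by symmetry we may give them the value zero.

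From now on, let $X$ be a uniform word on the sections $t-\nu+1,\dots,t$, and let $O$ be its observation. In reversed time, $\sigma_{t-k}$ is the inner product of $X$ with $D^k(g_1,g_0)\bmod D^\nu$, for $0\le k<\nu$. These vectors are linearly independent. Their sums that involve $k=0$ form the set $\mathcal A'$ obtained from $\mathcal A$ by exchanging the two halves. So the function
\[
\varphi(X)=\sum_{c\in\mathcal A'}(-1)^{c\cdot X}
\]
equals $2^{\nu-1}(-1)^{\sigma_t}$ if $\sigma_{t-1}=\dots=\sigma_{t-\nu+1}=0$, and it is zero otherwise. The information about a uniform bit is at most the total variation distance between the two conditional output laws. Here that distance equals $\E\bigl|\sum_X\varphi(X)P(X|O)\bigr|$.

Let $\zeta=(1+\delta/2)\nu$. Let $P'(X|O)$ equal $P(X|O)$ where this is at most $2^{-\zeta}$, and zero elsewhere. The variable $-\log P(X|O)$ is independent of $X$ and has the law of $Z$, and $\E|\varphi(X)|=1$. Replacing $P$ by $P'$ therefore costs at most $\Pr(Z<\zeta)$, which is exponentially small by (\ref{eq:mgf}).

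Put $\widehat P_c=\sum_X(-1)^{c\cdot X}P'(X|O)$. Changing the sign of one $\tau$ preserves the law of $O$, and it changes the sign of $\widehat P_c$ exactly when $c$ contains that position. Hence the $\widehat P_c$ are orthogonal. Moreover, $\E\widehat P_c^2$ depends only on the two weights of $c$. Goodness and Parseval's identity give
\[
\E\Bigl(\sum_{c\in\mathcal A'}\widehat P_c\Bigr)^2\le\nu^32^{-\nu}\sum_{\text{all }c}\E\widehat P_c^2\le\nu^32^{-\nu}2^{2\nu-\zeta}=\nu^32^{-\delta\nu/2}.
\]
Thus $\Psi\le\Pr(Z<\zeta)+\nu^{3/2}2^{-\delta\nu/4}$.
\end{IEEEproof}

The error terms in Lemma~\ref{lem:exp} are small but positive. The point of the next lemma is that Lemma~\ref{lem:union} removes them entirely when $S=\one$.

\begin{lemma}\label{lem:key}
Let $q\ge2$ and $0<\kappa\le1/2$. There is a $\gamma>0$ such that, for all good encoders of large enough memory and all $S$, $V$, and $y$ with $C(V)\ge\kappa$,
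\[
U(y)\ge\min\{h/2,\ qC(V)-H(S)-q2^{-\gamma\nu}\}.
\]
If $S=\one$, the term $q2^{-\gamma\nu}$ can be omitted.
\end{lemma}
\begin{IEEEproof}
Use Lemma~\ref{lem:exp} with $\delta=\kappa^2/24$. Since $x^2\preceq Sy^q$, we have $h\ge H(x^2)\ge H(x)^2$. There are three cases.

1) Let $H(x)\le C(V)-\delta$. If $h\ge4\cdot2^{-\gamma\nu}$, then $\Phi\le h/4$. Otherwise, $B(x)\le h^{1/4}\le\nu^{-3}$ and $B(V)\le\sqrt{1-\kappa}$. Lemmas~\ref{lem:union} and \ref{lem:good} then give $\Phi\le H(x^2)/4\le h/4$.

2) Let $|H(x)-C(V)|<\delta$. Mix $x$ with $\zero$ to obtain $x'\preceq x$ with $H(x')=C(V)-\delta$. By Lemma~\ref{lem:der}, $\Phi(x)\le2^{-\gamma\nu}+2\delta\le\kappa^2/8$. Since $h\ge(\kappa-\delta)^2\ge\kappa^2/2$, again $\Phi\le h/4$.

3) Let $H(x)\ge C(V)+\delta$. Then $\Psi\le2^{-\gamma\nu}$, and the bound follows from (\ref{eq:U}). For $S=\one$ we show that $q\Psi\le\Delta$. This is clear if $\Delta\ge q2^{-\gamma\nu}$. Otherwise, $\chi(x)\le\nu^{-3}$ by Lemma~\ref{lem:delta}. Also, $H(V)\ge\delta$, so $\chi(V)\le1-\delta^2$ by (\ref{eq:std}). For large $\nu$, Lemmas~\ref{lem:union} and \ref{lem:good} give $q\Psi\le\chi(x)^2/16\le\Delta$.
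\end{IEEEproof}

\begin{theorem}\label{th:two}
For every $q\ge2$ there is a $\nu_0$ such that $(G,q)$ achieves capacity on all BMS channels for every good encoder $G$ of memory $\nu\ge\nu_0$. In particular, two copies of one fixed encoder achieve capacity on all BMS channels at all rates in $[1/2,1)$.
\end{theorem}
\begin{IEEEproof}
Lemma~\ref{lem:key} with $S=\one$ and $\kappa=1/q$ implies (\ref{eq:crit}), since $h\le1$. Good encoders exist by Lemma~\ref{lem:good}.
\end{IEEEproof}

\subsection{Remarks}

For $q=2$ the constituent decoders are usually run alternately. The first then produces our messages of the odd iterations, and the second those of the even iterations. The proof of Lemma~\ref{lem:de} bounds the error by $H(Sy_i^{(\ell)}y_i^{(\ell+1)})\le H(S(y_i^{(\ell)})^2)$, so all results hold for this schedule too.

Our theorems concern bit errors. By Markov's inequality, an outer code that corrects a fraction $\sqrt\epsilon$ of errors turns $P_b\le\epsilon$ into a frame error probability of at most $\sqrt\epsilon$. The rate of such a code can tend to $1$ as $\epsilon\to0$.

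\section{Systematic Codes and Low Rates}\label{sec:sys}

We now show that conventional systematic turbo codes come exponentially close to capacity as the memory grows, and no closer.

\begin{theorem}\label{th:sys}
Let $q\ge2$ and $1/(q+1)\le R<1$. There is a $\gamma'>0$ such that the following holds for every good encoder of large enough memory $\nu$ and every $\epsilon>0$. There are an integer $\ell$ and arbitrarily long systematic turbo codes with $q$ branches and rate at least $R-\epsilon$ that have $P_b\le\epsilon$ after $\ell$ iterations on every BMS channel with $R+2^{-\gamma'\nu}\le C(W)\le1-\epsilon$.
\end{theorem}
\begin{IEEEproof}
Take $S=W$ and $\rho=(1-R)/(qR)\le1$. The rate tends to $R$ as $M\to\infty$ and then $s\to\infty$. We have $C(V)\ge(1-R)/q$ and $qC(V)-H(S)=(C(W)-R)/R$. Apply Lemma~\ref{lem:key} with $\kappa=(1-R)/q$, and let $\gamma'=\gamma/2$. For large $\nu$ we obtain $U(y)\ge2^{-\gamma\nu}H(Sy^q)$ for all $y$. Lemmas~\ref{lem:sat} and \ref{lem:de}, with $s$ large, complete the proof.
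\end{IEEEproof}

The converse rests on the classical observation that short parity checks among transmitted bits cost rate \cite{gal63,sas03}.

\begin{theorem}\label{th:conv}
Let $q\ge2$ and $0<R<1$. Consider turbo codes with $q$ branches of memory $\nu$, with $K\to\infty$ and $K/N\to R$, and with arbitrary interleavers, frozen bits, and puncturing. Assume that the codes are systematic or that $R<1/q$. If $P_b\to0$ under some decoder on a BEC of capacity $C$, then $C\ge R+2^{-\Gamma\nu}$, where $\Gamma$ depends only on $q$ and $R$.
\end{theorem}
\begin{IEEEproof}
Take a branch with the most transmitted parity bits. Together with the transmitted information bits, it has $N'\ge N/q$ bits. For systematic codes, $N'\ge K+(N-K)/q$. In both cases $N'\ge(1+3\eta)K$ for large $K$, where $\eta\in(0,1)$ depends only on $q$ and $R$.

Order these bits along the trellis and form $J=\lfloor N'/b\rfloor$ blocks of $b=b_0\nu$ consecutive bits, where $b_0\ge2$ is an integer. A block whose sections contain $k$ unfrozen inputs is a linear function of these inputs and one state. Its bits can therefore be linearly independent only if $k\ge b-\nu$. The numbers $k$ sum to at most $K+J$. So at most $(K+J)/(b-\nu)$ blocks are independent, which is at most $J/(1+\eta)$ if $b_0$ is large in terms of $\eta$ and $K$ is large.

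Hence at least $\eta J/2$ blocks contain a linear dependence. Each is received in full with probability $C^b$, and then it lowers the rank of the received bits by at least one. The mutual information between the message and the output is thus at most $NC-\eta JC^b/2$. Fano's inequality gives $R\le C-\eta C^b/(2qb)$. In particular $C\ge R$, and so $C-R\ge\eta R^b/(2qb)\ge2^{-\Gamma\nu}$.
\end{IEEEproof}

\section{Conclusion and Future Work}\label{sec:end}

We have shown that a fixed parallel concatenation of convolutional encoders can achieve capacity under turbo decoding. With $q$ branches, this is possible exactly at the rates in $[1/q,1)$, and it is impossible for systematic codes, whose best gap is $2^{-\Theta(\nu)}$. On the BEC every encoder works. On general BMS channels almost every encoder of large memory works with two branches, and every encoder works with sufficiently many.

Three questions remain. We have not computed $\nu_0$ or $q_0$, and we do not know whether two copies of the $8$-state or $16$-state encoders suffice on the Gaussian channel. We have not bounded the interleaver length, and our bound on the number of iterations is surely far from optimal. Finally, it would be interesting to remove the small turbo stopping sets of \cite{ros06} from Construction~\ref{con}, so as to obtain a vanishing frame error probability on the BEC without an outer code.

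\end{document}
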